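\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\pf}{\noindent{\em Proof.}\ }
\newcommand{\qed}{\hfill $\Box$\\}
\renewcommand{\ni}{\noindent}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Fil}{{\rm Fil}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\Fr}{{\rm Fr}}

\begin{document}

\title{Quasi-canonical lifts in families\\ and the Andr\'e--Oort conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
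\maketitle

\begin{abstract}
A lift of an ordinary variety is quasi-canonical when its Hodge filtration is the one given by the slopes of frobenius. Consider any smooth projective family over a $p$-adic base that satisfies infinitesimal Torelli, and cohomology of degree less than $p-1$. We show that every irreducible component of the Zariski closure of a set of quasi-canonical points is of Shimura type. As an application, we prove the Andr\'e--Oort conjecture for geometric variations of arbitrary Hodge type, for points with motivic complex multiplication that are split and integral at a fixed large prime.
\end{abstract}

\begin{center}
{\large 0. Introduction}
\end{center}

The deformations of an ordinary K3 surface or abelian variety over a finite field form a formal torus, whose torsion points are the quasi-canonical lifts. These lifts have complex multiplication and are Zariski dense in moduli. They underlie Nygaard's proof of the Tate conjecture for ordinary K3 surfaces \cite{Ny} and the description of such surfaces by lattices (\cite{Yu}, \cite{Ta}). Yu observed that they can be recognized from cohomology: a lift is quasi-canonical exactly when its Hodge filtration is the filtration by slopes (\cite{Yu}, Lemmas 1.8 and 1.9). This condition makes sense for a lift of any ordinary variety. It is natural to ask which other families have many quasi-canonical lifts.\\

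We show that only families coming from Shimura varieties can. Call a subvariety of the base {\em of Shimura type} if its period map is dominant onto the period domain of its own monodromy group. That domain is then hermitian symmetric (\S 3.1).\\

\ni{\bf Theorem A} (Theorem 3.2). {\em Let $S$ be smooth and quasi-projective over $\ZZ_p$. Let $H$ be the $n$-th cohomology of a smooth projective family over $S$, with $n<p-1$, as in \S 1.1. Assume that infinitesimal Torelli holds for $H$ at every point of $S$. Then each irreducible component of the Zariski closure of any set of quasi-canonical points is of Shimura type.}\\

There is no restriction on the dimension of $S$, on the Hodge numbers, or on the ramification and residue fields of the points. For example, for almost all $p$, quasi-canonical lifts of Calabi--Yau hypersurfaces of dimension at least three are not Zariski dense in moduli (Corollary 3.3).\\

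Theorem A is a statement of Andr\'e--Oort type. Klingler \cite{Kl} conjectured that, for any polarized variation of Hodge structure, a subvariety with a Zariski dense set of CM points is special and of Shimura type. For Calabi--Yau families this is related to a question of Gukov and Vafa \cite{GV}. The conjecture is a theorem for Shimura varieties \cite{PST}. For general variations, its analogue for positive-dimensional special subvarieties is known (\cite{RU}, \cite{BKU}), but the statement about points is open. We obtain the following case of it.\\

\ni{\bf Theorem B} (Theorem 4.4). {\em Consider a smooth projective family over a number field with immersive period map. For all but finitely many primes $p$, the Andr\'e--Oort conjecture holds for the points that are integral at a given place over $p$ and have motivic complex multiplication by an algebra in which $p$ splits. If the period map is proper, integrality is automatic, and the conjecture holds for the points with motivic complex multiplication by any fixed algebra.}\\

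This is not the whole conjecture, for two reasons. We require the complex multiplication to be given by absolute Hodge classes, as the Hodge conjecture predicts. We also say nothing about sequences of CM points in which each prime splits only finitely often.\\

The closest earlier result is Moonen's theorem on canonical lifts of abelian varieties at a fixed prime \cite{Mo}, which Yafaev extended to other Shimura varieties \cite{Ya}. For Jacobians, the scarcity of canonical lifts goes back to Dwork and Ogus \cite{DO}. The proofs of Moonen and Yafaev use Hecke correspondences on an ambient Shimura variety. A general period domain has no such algebraic quotient, and we work on $S$ alone.

Several ideas are borrowed. The parameters of \S 1 are Deligne's canonical coordinates \cite{De}, applied to adjacent slopes. The use of Galois conjugates of torsion points goes back to Lang \cite{La}. On a single formal torus, the resulting Manin--Mumford theorem is due to Monsky \cite{Mon} (see also \cite{Se}). That frobenius-stable subschemes of a formal torus are linear is used in \cite{dJN} and \cite{Mo}. The passage from $p$-adic to complex periods, followed by the Ax--Schanuel theorem of Bakker and Tsimerman \cite{BT}, is modelled on Lawrence and Venkatesh \cite{LV}. The main new step is in \S 2, where infinitely many residue discs and unbounded ramification are treated at once.\\

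There are two parts, of two sections each. In Part I, \S 1 attaches Serre--Tate parameters to an ordinary family, and \S 2 shows that the formal closure of a set of quasi-canonical points is linear in these parameters. In Part II, \S 3 deduces Theorem A and \S 4 deduces Theorem B.\\

\begin{center}
{\bf Notations}
\end{center}

\ni
$p$, a prime; $k=\bar{\FF}_p$; $W=W(k)$, with frobenius $\sigma$\\
$C$, the completion of $\bar{\QQ}_p$, with integers $\cO_C$ and a fixed field isomorphism $C\simeq\CC$\\
$\bar{\ZZ}_p$, the integers of $\bar{\QQ}_p$\\
$\mu_{p^m}$, $\mu_{p^\infty}$, the groups of $p$-power roots of unity\\

A smooth scheme over an unramified extension of $\ZZ_p$ is regarded as a smooth $\ZZ_p$-scheme. This only adds conjugate components to its geometric generic fiber.\\

\begin{center}
{\large {\bf I. Quasi-canonical points}}
\end{center}

\begin{center}
{\large 1. Serre--Tate parameters}
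\end{center}

\ni{\bf 1.1.}
Let $S$ be a smooth quasi-projective $\ZZ_p$-scheme and $f:\mathfrak{X}\to S$ a smooth projective morphism. Suppose that the sheaves $R^jf_*\Omega^i_{\mathfrak{X}/S}$ are locally free and that the Hodge--de Rham spectral sequence degenerates. Fix $n$ with $1\le n<p-1$. Let $H$ be $H^n_{dR}(\mathfrak{X}/S)$, or a direct summand cut out by a relative correspondence with coefficients in $\ZZ_{(p)}$. It carries the Hodge filtration $\Fil^\bullet$ and the Gauss--Manin connection $\nabla$. Let $\VV$ be the corresponding variation of Hodge structure on $S_{\CC}$. We assume infinitesimal Torelli in the following form.\\

\ni(T) {\em The Kodaira--Spencer map $T_{S/\ZZ_p}\to\bigoplus_i\Hom(\gr^iH,\gr^{i-1}H)$ is injective at every point of $S$, including the points of the special fiber.}\\

Let $A$ be the $p$-adic completion of the ring of an affine open of $S$, and let $\phi$ be a lift of frobenius to $A$. Crystalline cohomology gives a horizontal map $F:\phi^*H\to H$ over $A$. Since $n<p-1$, it is strongly divisible (\cite{Fa}, Theorem 6.2):
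\[ F(\phi^*\Fil^i)\subset p^iH,\qquad \sum_i p^{-i}F(\phi^*\Fil^i)=H. \tag{1.1.1} \]

\ni{\bf Definition 1.2.}
A point $s\in S(k)$ is {\em ordinary} if the Newton polygon of the $F$-crystal $H^{cris}_s$ equals the Hodge polygon of $H$. Let $x\in S(\bar{\ZZ}_p)$ reduce to $s$. We call $x$ {\em quasi-canonical} if $s$ is ordinary and the isomorphism
\[ H_x\otimes C\simeq H^{cris}_s\otimes_W C \]
of \cite{BO} carries $\Fil^i$ onto the sum of the parts of slope $\ge i$, for every $i$.\\

\ni{\bf 1.3.}
The ordinary points form an open subset of the special fiber. Until the end of \S 2, we assume that $S$ is affine, has \'etale coordinates $z_1,\dots,z_e$, and has an everywhere ordinary special fiber. Let $A$ be the completion of $\cO(S)$, and choose $\phi$ with $\phi(z_j)=z_j^p$.

Over $A$ there is an increasing filtration of $H$ by horizontal, $F$-stable direct summands $U_i$ such that $H=U_i\oplus\Fil^{i+1}$ and $p^{-i}F$ is an isomorphism on $U_i/U_{i-1}$ (\cite{Ka1}, Theorem 2.4.2; \cite{De}, \S 1.3). Put $H^i=U_i\cap\Fil^i$, so that $H=\bigoplus H^i$. Let $\nabla_0$ and $F_0$ be the connection and frobenius induced on $H^i\simeq U_i/U_{i-1}$. Griffiths transversality and (1.1.1) give
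\[ \nabla=\nabla_0+\kappa,\qquad F=\nu F_0,\qquad \nu=1+\nu_1+\nu_2+\cdots. \]
Here $\nu_j$ is an endomorphism of $H$ that lowers the grading by $j$. The $1$-form $\kappa$ is the Kodaira--Spencer map, and it takes values in
\[ \mathfrak{n}=\bigoplus_i\Hom(H^i,H^{i-1}). \]

With the frobenius $a\mapsto pF_0\,\phi^*(a)F_0^{-1}$, the module $\mathfrak{n}$ is a unit-root $F$-crystal. Let $\Lambda$ be the corresponding lisse $\ZZ_p$-sheaf on $\Spec A/p$, which extends uniquely to $\Spec A$. Let
\[ \TT=\Lambda\otimes_{\ZZ_p}\widehat{\mathbb{G}}_m, \]
a formal torus over $\Spf A$ with Lie algebra $\mathfrak{n}$.

For $s\in S(k)$, the completed local ring of $S_W$ at $s$ is $R_s=W[[u_1,\dots,u_e]]$, where $u_j=z_j-[z_j(s)]$. Let $D_s$ be the residue disc of its $\cO_C$-points. The lift $\phi$ extends $\sigma$-linearly to $R_s$, and $\phi(u_j)\in(pu_j,u_j^2)$. Over $R_s$, each $H^i$ has a basis in which $\nabla_0=d$ and $F_0=p^i\phi$. We use these bases throughout. They identify $\mathfrak{n}\otimes R_s$ with $\Lambda_s\otimes R_s$.\\

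\ni{\bf Lemma 1.4.} {\em There is a unique $\tau\in\Lambda_s\otimes W[1/p][[u]]$ with
\[ d\tau=\kappa,\qquad \phi(\tau)-p\tau=p\nu_1. \tag{1.4.1} \]
Its exponential is a closed immersion $q:\Spf R_s\to\TT_s$. If $x\in D_s$ is quasi-canonical, then $q(x)$ is a torsion point.}\\

\pf
The flatness of $d+\kappa$, separated by degree, gives
\[ d\kappa=0,\qquad \kappa\wedge\kappa=0. \tag{1.4.2} \]
Let $\varrho$ act on $H^i$ as $p^i$. The horizontality of $F$ reads
\[ d\nu+\kappa\nu=\nu\varrho\,\phi(\kappa)\varrho^{-1}=p^{-1}\nu\,\phi(\kappa). \]
Its part of degree one is $p\,d\nu_1=\phi(\kappa)-p\kappa$. So a primitive $\tau$ of $\kappa$ satisfies (1.4.1) exactly when its constant term $c$ satisfies $\sigma c-pc=p\nu_1(0)$. The unique solution is $c=\sum_{j\ge1}p^j\sigma^{-j}\nu_1(0)$.

Integrality follows by Dwork's argument (cf. \cite{De}, Th\'eor\`eme 1.4.2). Let $g$ be a coordinate of $\exp\tau$ in a basis of $\Lambda_s$. Then $\phi(g)=g^p\epsilon$ with $\epsilon\in1+pR_s$. The constant term of $g$ lies in $1+pW$, and its linear terms are integral because $\kappa$ is. Suppose that the terms of degree less than $r$ are integral, where $r\ge2$, and let $g_r$ be the part of degree $r$. Comparing degree $r$ terms gives
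\[ p\cdot(\text{unit})\cdot g_r\equiv\phi(g_r)_r \pmod{pR_s}. \]
The Gauss norm of the right side is at most $|p|^r\|g_r\|$, so $\|g_r\|\le1$. Hence $q=\exp\tau$ is a morphism of formal schemes. Since $d\log q=\kappa$, it is a closed immersion by (T).

Next, trivialize $H$ on the open disc by horizontal sections. Normalize the trivialization at $u=0$ by the slope decomposition, which splits $U_\bullet$. The result is a unipotent matrix $P=1+P_1+P_2+\cdots$ with
\[ dP=P\kappa,\qquad P\nu=\varrho\,\phi(P)\varrho^{-1}. \]
The second identity holds because it compares two horizontal maps that agree at $u=0$. In degree one these equations say that $P_1$ satisfies (1.4.1), so $P_1=\tau$.

The isomorphism of Definition 1.2 at $x$ is $P(x)$. Thus $x$ is quasi-canonical if and only if $P(x)$ preserves the filtration $\bigoplus_{j\ge i}H^j$, that is, if and only if $P(x)=1$. In that case $\log q(x)=0$.
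\qed

\ni{\bf 1.5.}
An element $\gamma\in\Gal(\bar{\QQ}_p/\QQ_p)$ acts on $C$ and transports $\Lambda_s$ to $\Lambda_{\gamma s}$. By the uniqueness in Lemma 1.4,
\[ q(\gamma x)=\gamma\,q(x). \]
The inertia group acts trivially on $\Lambda_s$. It therefore preserves every formal subtorus of $\TT_s$, and it acts on torsion points through the cyclotomic character, which maps it onto $\ZZ_p^\times$.

If $\gamma$ lifts frobenius, then $\gamma s=\phi(s)$, and the transport $\Fr:\Lambda_s\to\Lambda_{\phi(s)}$ does not depend on $\gamma$. Let $\Phi:\TT_s\to\TT_{\phi(s)}$ be the isogeny with cocharacter map $p\,\Fr$. The second equation of (1.4.1) becomes
\[ q(\phi(x))=\delta(x)\,\Phi(q(x)),\qquad \delta=\exp(p\nu_1). \tag{1.5.1} \]
Here $\delta$ is a section, over all of $\Spf A$, of the torus $\phi^*\TT$, which we identify with $\TT$ through $\Fr$.

The map $q$ exists only disc by disc. The next lemma shows that certain conditions on it are nevertheless closed on $\Spec A[1/p]$. For a closed formal subscheme $Y\subset\Spf A$, put $Y_s=Y(\cO_C)\cap D_s$.\\

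\ni{\bf Lemma 1.6.} {\em Let $Y\subset\Spf A$ be a closed formal subscheme and let $m\ge0$.

{\rm a)} The finite flat $A$-scheme $\TT[p^m]$ has a closed subscheme $\cY_m$ whose points over any $x\in D_s$ are the $\eta\in\TT_s[p^m]$ with $\eta\,q(x)\in q(Y_s)$.

{\rm b)} There is a closed subset of $\Spec A[1/p]$ that contains $x\in D_s$ if and only if some $x'\in Y_{\phi(s)}$ satisfies $q(x')^{p^m}=\Phi(q(x))^{p^m}$.}\\

\pf
Let $\Delta=\Spf A[[y]]$ be the completion of $\Spf A\times\Spf A$ along the diagonal, where $y_j$ is the difference of the two coordinates $z_j$. Let $A_\infty$ be the $p$-adic completion of the pro-finite-\'etale $A$-algebra that parametrizes bases of $\Lambda$. Over $A_\infty$, the form $\kappa$ is a tuple of closed $1$-forms $\kappa_j$. Put
\[ Q_j=\exp\int_z^{z+y}\kappa_j\ \in\ A_\infty[1/p][[y]]. \]
At any $k$-point of $A_\infty$ this series expands as $q_j(u+y)/q_j(u)$, which is integral. The ring $A_\infty/p$ is an increasing union of smooth $\FF_p$-algebras, so a nonzero element of it is nonzero at some $k$-point. Hence $Q_j\in A_\infty[[y]]$.

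A change of basis of $\Lambda$ transforms the $Q_j$ as it transforms the coordinates of $\TT$. They therefore descend to a morphism over $\Spf A$,
\[ Q:\Delta\to\TT,\qquad Q(x,x')=q(x')/q(x). \]
Its differential at $y=0$ is $\kappa$, so it is a closed immersion by (T).

Let $\cY=Q({\rm pr}_2^{-1}Y)\subset\TT$. Its fiber over $x\in D_s$ is $q(x)^{-1}q(Y_s)$. For a), take $\cY_m=\cY\cap\TT[p^m]$.

For b), consider $\delta\cdot\phi^*\cY\subset\phi^*\TT$. By (1.5.1), its fiber over $x$ is $\Phi(q(x))^{-1}q(Y_{\phi(s)})$. Its intersection with the $p^m$-torsion is finite over $A$, and so has closed image in $\Spec A[1/p]$.
\qed

\begin{center}
{\large 2. Linearity}
\end{center}

\ni{\bf 2.1.}
Let $\Sigma$ be a nonempty set of quasi-canonical points. Each $x\in\Sigma$ is a homomorphism $A\to\bar{\ZZ}_p$. Suppose that the intersection $I$ of their kernels is prime, and put
\[ B=A/I,\qquad Y=\Spf B,\qquad X=\Spec B[1/p]. \]
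Then $X$ is integral and $\Sigma$ is Zariski dense in it. Since $Y$ is defined over $\ZZ_p$, we have $\gamma Y_s=Y_{\gamma s}$ for every Galois element $\gamma$. Let $Y^{rig}$ be the rigid generic fiber of $Y$ over $C$. It is reduced and equidimensional.

The orders of the torsion points $q(x)$ may be unbounded. We first show that they are bounded modulo subtori that lie in $Y$.\\

\ni{\bf Proposition 2.2.} {\em There are an integer $m$ and a subset $\Sigma'\subset\Sigma$, dense in $X$, with the following property. For each $x\in\Sigma'$, with reduction $s$, there are a formal subtorus $\TT'\subset\TT_s$ and a point $\zeta\in\TT_s[p^m]$ such that}
\[ q(x)\in\zeta\,\TT'(\cO_C)\subset q(Y_s). \]

\pf
Over $X$, the scheme $\TT[p^m]=\Lambda\otimes\mu_{p^m}$ is finite \'etale. Fix a geometric generic point $\xi$ of $X$, and let
\[ G=\bigcup_m\cY_{m,\xi}\ \subset\ \Lambda_\xi\otimes\mu_{p^\infty}. \]
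Choose a saturated sublattice $\Lambda'\subset\Lambda_\xi$ that is maximal subject to $\Lambda'\otimes\mu_{p^\infty}\subset G$. The zero lattice satisfies this condition, so one exists.

For each $x\in\Sigma$, with reduction $s$, choose a specialization of $\xi$ to $x$. It identifies $\Lambda_\xi$ with $\Lambda_s$ and identifies the roots of unity at the two points. As $\cY_m$ is closed, it carries $\cY_{m,\xi}$ into $\cY_{m,x}$. There is a dense open $X_m\subset X$ over which $\cY_m$ is both open and closed in $\TT[p^m]$, as a subset. For $x\in X_m$ the map $\cY_{m,\xi}\to\cY_{m,x}$ is thus bijective.

Let $\TT'_x\subset\TT_s$ be the subtorus that corresponds to $\Lambda'$. By Lemma 1.6 a), $q(Y_s)$ contains $q(x)\eta$ for every torsion point $\eta$ of $\TT'_x$. A power series over $\cO_C$ that vanishes at all torsion points of a formal torus is zero, by Weierstrass preparation in one variable at a time. So $q(x)\TT'_x\subset q(Y_s)$. The point $q(x)$ is torsion by Lemma 1.4, and applying the inertia group gives
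\[ q(x)^a\,\TT'_x\subset q(Y_s)\qquad\text{for all }a\in\ZZ_p^\times. \tag{2.2.1} \]

We claim that, for some $m$, every $x\in\Sigma\cap X_m$ satisfies $q(x)^{p^m}\in\TT'_x$. Suppose not. For each $m\ge1$, choose $x\in\Sigma\cap X_m$ such that $q(x)$ has order greater than $p^m$ in $\TT_s/\TT'_x$. Letting $a$ run through $1+p\ZZ_p$ in (2.2.1), we see that $q(x)^{-1}q(Y_s)$ contains the group generated by $q(x)^p$ and $\TT'_x$. Modulo $\TT'_x$, this group is cyclic of order at least $p^m$.

Since $x\in X_m$, we can transport this to $\xi$. We find $\lambda_m\in\Lambda_\xi$, not divisible by $p$ in $\Lambda_\xi/\Lambda'$, such that
\[ (\Lambda'+\ZZ_p\lambda_m)\otimes\mu_{p^m}\subset G. \]
By compactness the $\lambda_m$ have an accumulation point $\lambda$. Then $\Lambda'+\ZZ_p\lambda$ is saturated and strictly larger than $\Lambda'$, and $(\Lambda'+\ZZ_p\lambda)\otimes\mu_{p^\infty}\subset G$. This contradicts maximality and proves the claim.

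Take $\Sigma'=\Sigma\cap X_m$. Since $\TT'_x$ is a direct factor of $\TT_s$, the coset $q(x)\TT'_x$ contains a point $\zeta$ killed by $p^m$.
\qed

\ni{\bf Proposition 2.3.} {\em Let $m$ be as above. For every $s$ and every $x\in Y_s$, there is $x'\in Y_{\phi(s)}$ with $q(x')^{p^m}=\Phi(q(x))^{p^m}$.}\\

\pf
By Lemma 1.6 b), it is enough to treat $x\in\Sigma'$. Write $q(x)=\zeta\theta$ with $\theta\in\TT'$, as in Proposition 2.2. Let $\gamma$ be a Galois element that lifts frobenius. Then $q(Y_{\phi(s)})$ contains
\[ \gamma(\zeta\TT')=\gamma(\zeta)\,\Fr(\TT'). \]
Now $\Phi(\theta)$ lies in $\Fr(\TT')$. So there is $x'\in Y_{\phi(s)}$ with $q(x')=\gamma(\zeta)\Phi(\theta)$. The quotient $q(x')/\Phi(q(x))=\gamma(\zeta)/\Phi(\zeta)$ is killed by $p^m$.
\qed

\ni{\bf Theorem 2.4.} {\em Let $x\in\Sigma$ be a smooth point of $Y^{rig}$, with reduction $s$. Then $\tau$ maps the germ of $Y^{rig}$ at $x$ isomorphically onto the germ at $0$ of a linear subspace $\mathfrak{a}\subset\Lambda_s\otimes C$. The elements of $\mathfrak{a}$ commute with each other as endomorphisms of $H_x\otimes C$.}\\

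\pf
Choose $M\ge m$ with $q(x)^{p^M}=1$. Let $E$ be the set of points $y\in Y(\cO_C)$ that reduce into the frobenius orbit of $s$ and satisfy $q(y)^{p^M}=1$. The orbit is finite and $q$ is injective on each disc, so $E$ is finite.

The logarithm is \'etale. So for $y\in E$ with reduction $t$, the map $\tau$ identifies the germ of $Y^{rig}$ at $y$ with an analytic germ $\mathcal{G}_y$ at the origin of $\Lambda_t\otimes C$.

Let $w\in Y_t$ be close to $y$. Proposition 2.3 gives $w'\in Y_{\phi(t)}$ with $q(w')=\eta\,\Phi(q(w))$ for some $\eta\in\TT_{\phi(t)}[p^m]$. The set $q(Y_{\phi(t)})$ is closed and there are finitely many $\eta$. So if $w$ is close enough to $y$, then $\eta\,\Phi(q(y))=q(y')$ for some $y'\in Y_{\phi(t)}$, and $w'$ is close to $y'$. Moreover $y'\in E$ and $\tau(w')=p\,\Fr(\tau(w))$. Therefore
\[ p\,\Fr(\mathcal{G}_y)\subset\bigcup_{y'\in E\cap Y_{\phi(t)}}\mathcal{G}_{y'}. \]

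All irreducible components of the germs $\mathcal{G}_y$ have the same dimension, and $p\,\Fr$ is a linear isomorphism. It thus induces an injective map from the finite set of these components to itself, which must be a permutation. In particular, the smooth germ $\mathcal{G}_x$ is preserved by some power
\[ L=(p\,\Fr)^r=p^rg,\qquad r\ge1,\quad g\in{\rm GL}(\Lambda_s). \]
Every eigenvalue of $L$ has absolute value $|p|^r$.

Let $\mathfrak{a}$ be the tangent space of $\mathcal{G}_x$. Suppose that $\mathcal{G}_x$ differs from $\mathfrak{a}$, and let $j\ge2$ be the first order at which it does. The difference in that order is a nonzero element of
\[ \Hom\bigl(\Sym^j\mathfrak{a},\ (\Lambda_s\otimes C)/\mathfrak{a}\bigr), \]
and it is fixed by $L$. But all eigenvalues of $L$ on this space have absolute value $|p|^{r(1-j)}\ne1$. Hence $\mathcal{G}_x$ is the germ of $\mathfrak{a}$.

Finally, $\kappa=d\tau$, so the identity $\kappa\wedge\kappa=0$ of (1.4.2) says that $\mathfrak{a}$ is commutative.
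\qed

\begin{center}
{\large {\bf II. Applications}}
\end{center}

\begin{center}
{\large 3. Subvarieties of Shimura type}
\end{center}

\ni{\bf 3.1.}
We return to the general setting of \S 1.1. Let $Z\subset S_{\CC}$ be an irreducible closed subvariety with smooth locus $Z^\circ$. Let ${\sf G}_Z$ be the identity component of the Zariski closure of the monodromy of $\VV$ on $Z^\circ$. It is semisimple and normal in the generic Mumford--Tate group of $Z$ \cite{An}. The period map of the universal cover of $Z^\circ$ takes values in an orbit $\mathcal{D}_Z$ of ${\sf G}_Z(\RR)^+$. This orbit is open in a flag variety $\check{\mathcal{D}}_Z$ of ${\sf G}_Z$. By (T), we have $\dim Z\le\dim\mathcal{D}_Z$.

We say that $Z$ is {\em of Shimura type} if $\dim Z=\dim\mathcal{D}_Z$. In that case every tangent direction of $\mathcal{D}_Z$ is horizontal. So ${\rm Lie}\,{\sf G}_Z$ has only the Hodge types $(-1,1)$, $(0,0)$ and $(1,-1)$, and $\mathcal{D}_Z$ is hermitian symmetric. The period map of a finite cover of $Z^\circ$ is then dominant onto a connected Shimura variety. Points are of Shimura type.

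We use the Ax--Schanuel theorem in the following form (\cite{BT}, Theorem 1.1). Let $\Gamma\subset Z^\circ\times\check{\mathcal{D}}_Z$ be the graph of the multivalued period map, and let $V\subset Z^\circ\times\check{\mathcal{D}}_Z$ be an algebraic subvariety. Let $U$ be an irreducible analytic component of $V\cap\Gamma$ such that
\[ \codim U<\codim V+\codim\Gamma. \]
Then the projection of $U$ lies in a proper algebraic (indeed weakly special) subvariety of $Z^\circ$.\\

\ni{\bf Theorem 3.2.} {\em In the setting of \S 1.1, let $\Sigma$ be any set of quasi-canonical points. Then every irreducible component $Z$ of the Zariski closure of $\Sigma$ in $S_{\CC}$ is of Shimura type.}\\

\pf
We may assume that $\Sigma$ is a dense subset of $Z$. If $\Sigma$ is written as a finite union of subsets, one of them is still dense. So we may shrink $S$ to be as in \S 1.3. The intersection of the kernels of the $x\in\Sigma$ is a radical ideal of the noetherian ring $A$. Dividing $\Sigma$ according to its minimal primes, we may assume that we are in the situation of \S 2.1.

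The variety $Z$ is defined over $\bar{\QQ}_p$. Let $Z_0$ be its image in $S_{\QQ_p}$, with the reduced structure. As $\Sigma$ is dense in $Z_0$, the natural map $\cO(Z_0)\to B[1/p]$ is well defined and injective. We can therefore choose $x\in\Sigma$ that is a smooth point of both $X$ and $Z_0$. Let $\mathcal{Z}$ be the formal germ of $Y^{rig}$ at $x$, and let $d$ be its dimension.

The domain $B[1/p]$ embeds in its completion at $x$, so $\mathcal{Z}$ is Zariski dense in $Z_0$. Its Zariski closure over $C$ is then a geometric component of $Z_0$. The only such component through $x$ is $Z$. Hence $\mathcal{Z}$ is Zariski dense in $Z$.

By Theorem 2.4, the connection on $\mathcal{Z}$ is $d+d\tau$, where $\tau$ takes values in a $d$-dimensional space $\mathfrak{a}$ of commuting nilpotent endomorphisms. So $\exp\tau$ is the horizontal trivialization along $\mathcal{Z}$ that equals the identity at $x$. The formal period map on $\mathcal{Z}$ is therefore $\exp(\tau)\Fil_x$. It factors through the Zariski closure $N$ of $\exp(\mathfrak{a})\Fil_x$, an algebraic variety of dimension at most $d$.

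The formal period map at $x$ depends only on the algebraic data $(H,\nabla,\Fil)$. Under $C\simeq\CC$, it is the Taylor expansion of the complex period map. Consider the complex analytic germ at $x$ formed by the points of $Z^\circ$ whose period lies in $N$. Its completion contains $\mathcal{Z}$. As $\mathcal{Z}$ is irreducible, it lies in the completion of one irreducible branch $T$ of this germ. Then $\dim T\ge d$, and $T$ is Zariski dense in $Z$.

Let $N'$ be an irreducible component of $N\cap\check{\mathcal{D}}_Z$ that contains the periods of $T$, and put $V=Z^\circ\times N'$. Let $U$ be a component of $V\cap\Gamma$ that contains the graph over $T$. With $b=\dim\check{\mathcal{D}}_Z$, we have
\[ \codim U\le\dim Z+b-d,\qquad \codim V\ge b-d,\qquad \codim\Gamma=b. \]
If $\dim Z<b$, the Ax--Schanuel theorem places $T$ in a proper algebraic subvariety of $Z^\circ$, a contradiction. Hence $\dim Z=b$.
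\qed

Ordinary Calabi--Yau varieties have distinguished lifts to the Witt vectors under mild hypotheses \cite{BrT}. The next result shows that, for hypersurfaces beyond quartic surfaces, no choice of lifts can be both quasi-canonical and dense.\\

\ni{\bf Corollary 3.3.} {\em Let $n\ge2$ and $d\ge n+2$, with $(n,d)\ne(2,4)$. For all but finitely many $p$, the smooth hypersurfaces of degree $d$ in $\mathbb{P}^{n+1}$ over $\bar{\ZZ}_p$ that are quasi-canonical for the primitive cohomology are not Zariski dense in moduli.}\\

\pf
After inverting finitely many primes, the moduli stack of these hypersurfaces is a smooth Deligne--Mumford stack. Let $S$ be an affine \'etale atlas. Every $\bar{\ZZ}_p$-point of the stack lifts to $S$. Condition (T) holds in characteristic zero \cite{Gr}, and hence for almost all $p$.

Let $Z$ be a component of $S_{\CC}$. Then ${\sf G}_Z$ is the full symplectic or special orthogonal group \cite{Be}. Its Lie algebra contains the Hodge type $(n,-n)$ if $n$ is odd, and the type $(n-1,1-n)$ if $n\ge4$ is even. If $n=2$, it contains the type $(2,-2)$, because $h^{2,0}\ge2$. So $Z$ is not of Shimura type, and Theorem 3.2 applies.
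\qed

\ni{\bf 3.4.}
Let $N\ge5$, and consider the Dwork family
\[ x_1^N+\cdots+x_N^N=N\psi\,x_1\cdots x_N,\qquad \psi^N\ne1. \]
Let $H$ be the part of the primitive cohomology fixed by the diagonal group $\{(\zeta_i)\in\mu_N^N:\prod\zeta_i=1\}$. It has weight $N-2$ and rank $N-1$, and its nonzero Hodge numbers equal $1$. Its connected monodromy group is ${\rm Sp}_{N-1}$ for odd $N$ and ${\rm SO}_{N-1}$ for even $N$. For odd $N$, every local monodromy has infinite order. For these facts see \cite{Ka2}.

For $p>N$, the residue calculus of \cite{Gr} identifies the graded pieces of $H$ with the lines spanned by the powers of $x_1\cdots x_N$ in the Jacobian ring. The Kodaira--Spencer map is multiplication by this monomial, up to units. So (T) holds. The period domain has dimension greater than one, and Theorem 3.2 gives the following.\\

\ni{\bf Corollary 3.5.} {\em For every $N\ge5$ and every prime $p>N$, the Dwork family has only finitely many quasi-canonical points over $\bar{\ZZ}_p$.} \qed

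\begin{center}
{\large 4. Complex multiplication}
\end{center}

\ni{\bf 4.1.}
Now let $S$ be smooth and quasi-projective over a number field $K\subset\CC$. Let $\VV$ be the $n$-th cohomology of a smooth projective family over $S$, or a summand cut out by a relative correspondence. Assume that its period map is an immersion. Fix a model of all these data over a ring of integers of $K$ with finitely many primes inverted. For all but finitely many $p$, its completions over $p$ satisfy the assumptions of \S 1.1. Every place $v$ of $\bar{\QQ}\subset\CC$ over $p$ is induced by a suitable isomorphism $C\simeq\CC$.

Let $E$ be a commutative semisimple $\QQ$-algebra whose dimension is the rank of $\VV$. A point $x\in S(\bar{\QQ})$ has {\em motivic complex multiplication by $E$} if $E$ acts faithfully on $\VV_x$ by absolute Hodge endomorphisms, for instance by algebraic correspondences. The Hodge structure $\VV_x$ is then of CM type. Also, an open subgroup of the Galois group commutes with $E$ (\cite{DM}, I, Proposition 2.9). It therefore acts on $\VV_x\otimes\QQ_\ell$ through $(E\otimes\QQ_\ell)^\times$, for every $\ell$.

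We say that $p$ {\em splits} in $E$ if $E\otimes\QQ_p$ is a product of copies of $\QQ_p$. We call the period map {\em proper} if every holomorphic punctured disc in $S_{\CC}$ that tends to the boundary of a compactification has local monodromy of infinite order. This holds, for example, when $S$ is projective.\\

\ni{\bf Lemma 4.2.} {\em Let $p$ be a prime at which the assumptions of \S 1.1 hold, and let $v$ be a place over $p$. Suppose that $x$ is integral at $v$ and has motivic complex multiplication by an algebra in which $p$ splits. Then $x$ is quasi-canonical.}\\

\pf
Over a finite extension of the local field of $x$, the representation $\VV_x\otimes\QQ_p$ is a sum of characters with values in $\QQ_p^\times$. By the crystalline comparison theorem \cite{Fa}, the filtered $\phi$-module of $x$ is a sum of weakly admissible modules of rank one. In each of these, the slope equals the jump of the filtration. So the reduction of $x$ is ordinary, and $\Fil^i$ is the sum of the parts of slope $\ge i$.
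\qed

\ni{\bf Lemma 4.3.} {\em Suppose that the period map is proper. Then, for all but finitely many $p$, every point with motivic complex multiplication is integral at every place over $p$.}\\

\pf
Choose a smooth projective compactification of $S$ with a simple normal crossing boundary. It has good reduction as a pair for almost all $p$. For such $p$ and $\ell\ne p$, the $\ell$-adic sheaf of $\VV$ is lisse on the model of $S$. By Abhyankar's lemma it is tame along the boundary.

Suppose that $x$ is not integral at $v$. Then its closure meets some boundary components $D_1,\dots,D_r$, with multiplicities $m_i>0$. Let $N_i$ be the logarithm of the unipotent part of the local monodromy around $D_i$. An open subgroup of the inertia group at $v$ acts on $\VV_x\otimes\QQ_\ell$ by
\[ g\mapsto\exp\Bigl(t_\ell(g)\sum m_iN_i\Bigr), \]
where $t_\ell$ is the $\ell$-adic tame character.

The boundary stratum in question is smooth over the base, so it has points in characteristic zero. Thus $\sum m_iN_i$ is also the monodromy logarithm of a complex disc that meets the $D_i$ with multiplicities $m_i$. By properness it is nonzero. Every open subgroup of the Galois group then contains an element that acts as a nontrivial unipotent. This is impossible if one of them acts through $(E\otimes\QQ_\ell)^\times$.
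\qed

\ni{\bf Theorem 4.4.} {\em In the setting of \S 4.1, the following holds for all but finitely many primes $p$ and every place $v$ over $p$. Let $\Sigma$ be a set of points, each integral at $v$ and each with motivic complex multiplication by some algebra in which $p$ splits. Then every irreducible component of the Zariski closure of $\Sigma$ is a special subvariety of Shimura type.

If the period map is proper, the integrality assumption may be omitted. In that case the conclusion also holds for any set of points with motivic complex multiplication by a fixed algebra $E$.}\\

\pf
Let $Z$ be a component. By Lemma 4.2 and Theorem 3.2, it is of Shimura type. It remains to see that it is special, that is, maximal among the irreducible subvarieties with its generic Mumford--Tate group ${\sf M}$.

Since ${\sf G}_Z$ is normal in ${\sf M}$, we can write ${\sf M}^{ad}={\sf G}_Z^{ad}\times{\sf M}'$. The component of the period map along ${\sf M}'$ is constant. Its value has Mumford--Tate group ${\sf M}'$, as one sees at a Hodge generic point of $Z$. It is also of CM type, as one sees at a point of $\Sigma\cap Z^\circ$. So the adjoint group ${\sf M}'$ is a torus, and hence trivial.

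The Mumford--Tate domain of $Z$ is therefore $\mathcal{D}_Z$. Because the period map is immersive, the smallest special subvariety containing $Z$ has dimension at most $\dim\mathcal{D}_Z=\dim Z$. So it equals $Z$.

The second assertion follows from Lemma 4.3. For the last one, choose a large prime that splits in $E$.
\qed

\ni{\bf Corollary 4.5.} {\em In the setting of \S 4.1, let $S$ be a geometrically connected curve with proper period map that is not of Shimura type. Then every sufficiently large prime splits in the algebras of only finitely many points with motivic complex multiplication. In particular, each algebra occurs at only finitely many points. This applies to the Dwork family of every odd degree $N\ge5$.}\\

\pf
An infinite set of points is Zariski dense in $S$, so this follows from Theorem 4.4. The hypotheses for the Dwork family were checked in \S 3.4.
\qed

\ni{\bf Remark 4.6.}
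The proof of Theorem 3.2 uses only that $\tau(x)=0$, which is the splitting of the extensions between adjacent slopes. The theorem therefore holds for this larger class of points. For K3 surfaces and abelian varieties the two classes coincide, and both consist of the lifts studied in \cite{Ny} and \cite{Yu} and in classical Serre--Tate theory.

\end{document}
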